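\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title[Hyperbolicity and the logarithmic Miyaoka--Yau inequality]
{Hyperbolicity of quasi-projective manifolds with almost vanishing Miyaoka--Yau class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q45, 14J60, 14G17}
\keywords{Green--Griffiths--Lang conjecture, logarithmic Miyaoka--Yau inequality, Frobenius morphism, second main theorem}

\begin{abstract}
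We prove the logarithmic Green--Griffiths--Lang conjecture, in every dimension, for log smooth pairs $(X,D)$ which are close to equality in the Miyaoka--Yau inequality. The divisor $K_X+D$ is only assumed to be nef, big, and big on each prime divisor outside $D$. The required closeness is explicit and depends only on the dimension. For the same pairs we obtain a second main theorem truncated at level one and a Vojta type inequality for curves. The proof uses reduction modulo $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S1}

Let $X$ be a smooth complex projective variety of dimension $n\geq2$ and $D$ a reduced simple normal crossing divisor. The logarithmic Green--Griffiths--Lang conjecture predicts that, if $K_X+D$ is big, then a single proper subvariety of $X$ contains all non-constant entire curves of $X\setminus D$.

For surfaces, the classical results on this conjecture are criteria in terms of Chern numbers. Miyaoka \cite{Miy} showed that a minimal surface of general type with $c_1^2>2c_2$ has almost everywhere ample cotangent bundle, and Lu and Yau \cite{LY} proved the conjecture for these surfaces. Building on work of Bogomolov \cite{Bog}, McQuillan \cite{McQ} reached the range $c_1^2>c_2$. The logarithmic versions are due to Lu \cite{Lu} and El Goul \cite{ElG}. These arguments begin with the Riemann--Roch theorem, and they rely on the fact that on a surface semistability controls $H^2$. In higher dimension the intermediate cohomology stands in the way.

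In this paper we give a criterion which is valid in all dimensions and involves only $c_1$ and $c_2$. Put
$$L=K_X+D,\qquad \Omega=\Omega_X^1(\log D),\qquad
\delta(X,D)=\big(2(n+1)c_2(\Omega)-nc_1(\Omega)^2\big)L^{n-2}.$$
When $L$ is nef and big, the logarithmic Miyaoka--Yau inequality says that $\delta(X,D)\geq0$; see \cite{TY, Tsu, GT}. Equality holds for smooth toroidal compactifications of ball quotients.

\begin{theorem}\label{main}
Assume that $L$ is nef and big, and that $L^{n-1}E>0$ for every prime divisor $E\not\subset D$. Let $0<\eta\leq\frac1{n+1}$ be a rational number such that
\begin{equation}\label{small}
\delta(X,D)\leq (n+1)^{9-5n}\,\eta^n\,L^n,
\end{equation}
and put $c=\frac1{n+1}-\eta$. Then for every ample divisor $A$ there is an integer $k>0$, with $kc\in\mathbb Z$, such that
$$\Sym^k\Omega\otimes\cO_X(-kcL-A)$$
is generated by its global sections on a dense open subset of $X$.
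\end{theorem}

The hypotheses on $L$ hold when $L$ is nef, big and ample modulo $D$, which is the setting of Tian and Yau \cite{TY}. It matters that $L$ may degenerate along the boundary, since this happens at every cusp of a ball quotient. It is also the main difficulty. In this generality $L$ is not known to be semiample, and no multiple of $L$ bounds the curvature of $\Omega$. For instance, if a connected component of $D$ is a K3 surface, then $\Omega^\vee(jL)$ is not nef for any $j$.

The theorem has two limitations. The constant in \eqref{small} is very small; for $n=2$ the results quoted above cover a much larger range. Moreover, we are not able to treat divisors $E\not\subset D$ with $L^{n-1}E=0$.

Our starting point is H.~M.~Sun's proof \cite{Sun} of the Bayer--Macr\`i--Toda inequality on threefolds with vanishing Chern classes. He bounds the cohomology of Frobenius pullbacks by restricting them to a surface. The use of Frobenius for Chern class inequalities goes back to Gieseker \cite{Gie}; see \cite{LLPZ} for a recent development. We apply the method to a bundle whose Chern classes vanish only approximately.

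The proof runs as follows. On a reduction of $X$ modulo $p$, the construction of Deligne and Illusie \cite{DI} gives an extension
$$0\to\cO\to V\to F^*\Omega\to0$$
with a logarithmic connection. This is the inverse Cartier transform \cite{OV, LSZ} of Simpson's Higgs bundle $\cO\oplus\Omega$ \cite{Sim}, which Langer \cite{Lan} used to prove inequalities of Miyaoka--Yau type. The connection makes $V$ nearly semistable, and the discriminant of $V$ is $p^2\delta(X,D)$. This gives a lower bound for $h^0-h^1$ of the twists of $V$ on a surface section $S$. Such bounds pass from $S$ to $X$ by summation over all smaller twists.

The key point is that $H^1$ on $S$ vanishes once the twist is below about $-(n+1)^5pL$, whatever the pair is (Proposition \ref{cutoff}). For this we need positivity only on finitely many curves of $S$. On the boundary curves it comes from the theorem of Campana and P\u aun. We then find that a small twist of $V$ has too many sections to lie in a subsheaf of smaller rank. Finally, the trace map and Castelnuovo--Mumford regularity carry generic generation back to characteristic zero.

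\subsection*{Applications}
Taking $\eta=\frac1{n+1}$, we obtain the logarithmic Green--Griffiths--Lang conjecture together with its geometric form.

\begin{corollary}\label{GGL}
Let $L$ be as in Theorem \ref{main}, and assume that $\delta(X,D)\leq(n+1)^{9-6n}L^n$. Then there is a Zariski closed subset $Z\subsetneq X$ containing $D$ such that:
\begin{enumerate}
\item every non-constant holomorphic map $\mathbb C\to X\setminus D$ has image in $Z$;
\item $Y\setminus D$ is of log general type for every positive-dimensional subvariety $Y\not\subset Z$.
\end{enumerate}
\end{corollary}

For smaller $\eta$ we obtain the inequalities conjectured by Griffiths and Vojta, with $c$ in place of the conjectured coefficient $1-\epsilon$.

\begin{corollary}\label{SMT}
In the situation of Theorem \ref{main} there is a Zariski closed subset $Z\subsetneq X$ containing $D$ with the following properties.
\begin{enumerate}
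\item If $\Gamma$ is a smooth projective curve and $\nu:\Gamma\to X$ is a non-constant morphism with $\nu(\Gamma)\not\subset Z$, then
$$c\deg\nu^*L<2g(\Gamma)-2+\#\nu^{-1}(D).$$
\item If $f:\mathbb C\to X$ is a non-constant holomorphic map with $f(\mathbb C)\not\subset Z$, then
$$c\,T_{f,L}(r)\leq N_f^{(1)}(r,D)+O(\log r)$$
for all $r$ outside a set of finite measure.
\end{enumerate}
\end{corollary}

Nadel \cite{Nad} proved that entire curves are degenerate on compactified locally symmetric varieties of high level. The next statement is an analogue under numerical hypotheses. The variety $Y$ in it need not be close to Miyaoka--Yau equality.

\begin{corollary}\label{cover}
Let $L$ be as in Theorem \ref{main}, assume that $\delta(X,D)\leq2^{-n}(n+1)^{9-6n}L^n$, and put $e=2(n+1)(n+2)$. Then all non-constant holomorphic maps $f:\mathbb C\to X$ with $f^*D\geq e(f^*D)_{\rm red}$ have image in one Zariski closed subset $Z\subsetneq X$. In particular, the Green--Griffiths--Lang conjecture holds for every smooth projective variety $Y$ with a generically finite surjection $\pi:Y\to X$ such that $\pi^*D\geq e(\pi^*D)_{\rm red}$.
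\end{corollary}

Examples with $0<\delta(X,D)\ll L^n$ exist in every dimension, and $Z$ can be larger than $D$; see Remark \ref{example}.

\subsection*{Organization of the paper}
Section \ref{S2} collects the results that we quote and three elementary estimates. In Section \ref{S3} we construct the bundle $V$ and study it on a curve and on a surface. Section \ref{S4} contains the proof of Theorem \ref{main}, and Section \ref{S5} the proofs of the corollaries.

\subsection*{Notation}
A coherent sheaf is \emph{generically generated} if its global sections generate it on a dense open set. For a vector bundle on a smooth projective curve, $\mu$ is the degree divided by the rank, and $\mu^+$ is the largest slope of a subbundle. For a nef $\mathbb Q$-divisor $\Lambda$ on $X$ we put $\mu_\Lambda=c_1\Lambda^{n-1}/\rk$ and define $\mu_\Lambda^+$ in the same way. We write $x_+=\max\{x,0\}$. For an entire curve $f$, we denote by $T_{f,L}$ its Nevanlinna characteristic function with respect to $L$, and by $N_f^{(1)}(r,D)$ the counting function of $(f^*D)_{\rm red}$.

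\subsection*{Convention}
Finitely many objects over $\mathbb C$ can be spread out over an integral affine scheme $T$ which is smooth over $\mathbb Z$. A \emph{reduction modulo $p$} is the geometric fibre over a closed point of $T$ of residue characteristic $p$. Such points exist for all large $p$. Since $T$ is smooth, every reduction lifts to the Witt vectors of length two.

We keep the same letters for objects and their reductions, and write $F$ for the absolute Frobenius morphism. We shrink $T$ whenever needed. In this way, finitely many given instances of smoothness, geometric irreducibility, ampleness, global generation and Harder--Narasimhan filtrations on curves are preserved by reduction. The constants in $O(\cdot)$ depend on the data in characteristic zero, but not on the closed point.

\section{Preliminaries}\label{S2}

From now on $(X,D)$ and $L$ satisfy the hypotheses in the first sentence of Theorem \ref{main}.

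\subsection{Logarithmic cotangent bundles}
We use the following two theorems.

\begin{theorem}[{\cite{Gue}, \cite[Theorem A]{GT}}]\label{ss}
If $(X,D)$ is a complex projective log smooth pair and $L=K_X+D$ is nef and big, then $\Omega_X^1(\log D)$ is $\mu_L$-semistable.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{CP}}]\label{CP}
If $(Y,B)$ is a complex projective log smooth pair with $B$ reduced and $K_Y+B$ pseudo-effective, then every torsion free quotient of $\Omega^1_Y(\log B)$ has non-negative degree with respect to every polarization.
\end{theorem}

Let $\Null(L)$ be the union of the positive-dimensional subvarieties $Y$ with $L^{\dim Y}Y=0$. It is a proper closed subset, and each of its irreducible components is such a subvariety \cite[Lemma 10.3.6]{Laz}. By our hypothesis, its divisorial components lie in $D$. We put
$$U=X\setminus(D\cup\Null(L)),\qquad R=n^4+2n^3+3n^2+4n+1,\qquad \rho=(n+1)R.$$
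Note that $\rho+1\leq(n+1)^5$.

\begin{lemma}\label{gen}
The bundle $G=\Omega^\vee(RL)$ is generated by global sections at every point of $U$.
\end{lemma}

\begin{proof}
We use the theorem of Angehrn and Siu \cite{AS} in the form given by Koll\'ar \cite[Theorems 5.8 and 5.9]{Kol}. It implies the following. Let $M$ be a nef and big divisor such that $M^{\dim Y}Y>(n^2+n)^{\dim Y}$ for all positive-dimensional subvarieties $Y$ containing one of two given points. Then $|K_X+M|$ is free at both points and separates them.

Apply this to $M=(n^2+n+1)L$, and multiply the sections by the equation of $D$. We find that $B=(n^2+n+2)L$ is free on $U$ and separates the points of $U$.

Fix $x\in U$, and let $\mathfrak a$ be the base ideal of the sections of $\cO(B)$ vanishing at $x$. Then $x$ is an isolated zero of $\mathfrak a$, and $\mathcal J(\mathfrak a^{n+1})\subset\mathcal J(\mathfrak m_x^{n+1})=\mathfrak m_x^2$. Nadel vanishing \cite[Corollary 9.4.15]{Laz} gives
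$$H^1\big(X,\cO(K_X+(n+1)B+L)\otimes\mathcal J(\mathfrak a^{n+1})\big)=0,$$
so $K_X+(n+1)B+L$ generates $1$-jets at $x$. Adding $D$ again, we see that $bL$ generates $1$-jets at $x$, where $b=(n+1)(n^2+n+2)+2$.

Choose sections $s_0,\dots,s_n$ of $\cO(bL)$ such that $s_0(x)\neq0$ and the $s_i/s_0$ are coordinates at $x$. The forms
$$s_0^n\bigwedge_{1\leq i\leq n,\ i\neq j}d(s_i/s_0),\qquad 1\leq j\leq n,$$
are regular sections of $\Omega_X^{n-1}(nbL)\subset(\wedge^{n-1}\Omega)(nbL)$, and they form a basis at $x$. Since $\wedge^{n-1}\Omega=\Omega^\vee(L)$ and $nb+1=R$, the lemma follows.
\end{proof}

\subsection{Connections on curves}
The next lemma is well known; compare \cite{SB}.

\begin{lemma}\label{conn}
Let $\Gamma$ be a smooth projective curve of genus $g$ over an algebraically closed field of characteristic $p$, and let $E$ be a bundle of rank $r$ on $\Gamma$.
\begin{enumerate}
\item Let $\nabla:E\to E(K_\Gamma+B)$ be a connection with logarithmic poles along a reduced divisor $B$. Then there is a non-zero $\nabla$-stable subbundle $E'$ with
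$$\mu^+(E)\leq\mu(E')+(r-1)(2g-2+\deg B)_+.$$
\item One has $\mu^+(F^*E)\leq p\mu^+(E)+(r-1)(2g-2)_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_1\subset E_2\subset\cdots$ be the Harder--Narasimhan filtration of $E$, with successive slopes $\mu_1>\mu_2>\cdots$. Let $E'=E_i$ be its first $\nabla$-stable term. For $j<i$, the connection induces a non-zero linear map $E_j\to(E/E_j)(K_\Gamma+B)$. Hence $\mu_j\leq\mu_{j+1}+2g-2+\deg B$. As $\mu_i\leq\mu(E')$, this proves (1).

For (2), apply (1) to the canonical connection on $F^*E$. By Cartier descent, its stable subbundles are pullbacks of subbundles of $E$.
\end{proof}

\subsection{Counting sections along a flag}
Let $H$ be a very ample divisor on a smooth projective $n$-fold $Y_n$ over an algebraically closed field, and put $d=H^n$. Let
$$Y_n\supset Y_{n-1}\supset\cdots\supset Y_2=S\supset Y_1=C$$
be smooth irreducible subvarieties with $Y_{i-1}\in|H|_{Y_i}|$. For a vector bundle $W$ we write $W(m)=W\otimes\cO(mH)$.

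\begin{lemma}\label{upper}
Let $i\geq2$, let $W$ be a bundle on $Y_i$, and let $M\subset H^0(Y_i,W(m))$ be a subspace generating a subsheaf of rank at most $r$. Then
$$\dim M\leq r\sum_{j\geq0}\binom{j+i-2}{i-2}\big(\mu^+(W|_C)+(m-j)d+1\big)_+.$$
\end{lemma}

\begin{proof}
Filter $M$ by the order of vanishing along $Y_{i-1}$. The $j$-th graded piece embeds in $H^0(Y_{i-1},W(m-j))$. It again generates a subsheaf of rank at most $r$, because the wedge product of any $r+1$ elements of $M$ is zero.

Repeat this down to $C$. The twist $m-j$ then occurs $\binom{j+i-2}{i-2}$ times. It remains to use the bound $h^0(C,E)\leq\rk(E)(\mu^+(E)+1)_+$ for the subsheaves $E\subset W(m-j)|_C$ so obtained.
\end{proof}

\begin{lemma}\label{lower}
Let $W$ be a bundle on $Y_n$, and put
$$\psi_i(m)=h^0(Y_i,W(m))-h^1(Y_i,W(m)).$$
If $n\geq3$, then
$$h^0(Y_n,W(m))\geq\sum_{j\geq0}\binom{j+n-3}{n-3}\psi_2(m-j).$$
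\end{lemma}

\begin{proof}
The first six terms of the cohomology sequence for $Y_{i-1}\subset Y_i$ give
$$\psi_i(m)\geq\psi_i(m-1)+\psi_{i-1}(m).$$
For $i\geq2$ we have $\psi_i(m)=0$ when $m\ll0$, by Serre duality and Serre vanishing. Hence $\psi_i(m)\geq\sum_{j\geq0}\psi_{i-1}(m-j)$ for $i\geq3$, and the sum is finite. The lemma follows by iteration.
\end{proof}

\section{The Deligne--Illusie extension}\label{S3}

\subsection{The choice of a flag}\label{flag}
Fix an ample divisor $A$ and a rational number $\epsilon>0$. Put $\Lambda=L+\epsilon A$ and
$$\sigma=\frac{n}{n+1}\cdot\frac{n\mu^+_\Lambda(\Omega)-L\Lambda^{n-1}}{\Lambda^n}\geq0,\qquad
\delta_\Lambda=\big(2(n+1)c_2(\Omega)-nL^2\big)\Lambda^{n-2}.$$

\begin{lemma}\label{sigma}
We have $\sigma\to0$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
Embed $\Omega$ in a direct sum of copies of $\cO(lA)$ for some $l>0$. If $E\subset\Omega$ has rank $r$, then $rlA-c_1(E)$ is effective. So $c_1(E)L^{n-1-j}A^j$ is bounded above independently of $E$, for each $j$. Expanding $\Lambda^{n-1}$ and using Theorem \ref{ss}, we obtain $\mu_\Lambda^+(\Omega)\leq L^n/n+O(\epsilon)$.
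\end{proof}

Let $a$ be a sufficiently large and divisible integer. Put $H=a\Lambda$ and $d=H^n$. Cutting $X=Y_n$ by general members of $|H|$, we obtain a flag as in Section \ref{S2} which is transversal to $D$.

\begin{lemma}\label{nef}
For such a flag we have $\mu^+(\Omega|_C)=a^{n-1}\mu_\Lambda^+(\Omega)$. Moreover, $G|_S$ is generically generated, and $G$ is nef on every irreducible curve $\Gamma\subset S$.
\end{lemma}

\begin{proof}
By the restriction theorems of Mehta--Ramanathan and Flenner \cite[Chapter 7]{HL}, a semistable sheaf stays semistable on a general complete intersection curve of large degree. Applied to the Harder--Narasimhan factors of $\Omega$, this gives the first assertion.

The set $S\cap(\Null(L)\setminus D)$ is finite. So $S$ meets $U$, and so does every curve $\Gamma\subset S$ not contained in $D$. By Lemma \ref{gen}, the bundle $G$ is generically generated on $S$ and on such a curve $\Gamma$. In particular it is nef on $\Gamma$.

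The remaining curves are the curves $\Gamma=D_i\cap S$, where $D_i$ is a component of $D$. Put $B_i=(D-D_i)|_{D_i}$, and consider the residue sequence
$$0\to\Omega^1_{D_i}(\log B_i)\to\Omega|_{D_i}\to\cO_{D_i}\to0.$$
The divisor $K_{D_i}+B_i=L|_{D_i}$ is nef. If $n=2$, this says that $\Omega^1_{D_i}(\log B_i)$ is nef on $\Gamma=D_i$. If $n\geq3$, then $\Gamma$ is a general complete intersection curve of large degree in $D_i$, and the same conclusion follows from Theorem \ref{CP} and the restriction theorem. Hence $\Omega|_\Gamma$ is nef, and so is $G|_\Gamma=(\wedge^{n-1}\Omega)((R-1)L)|_\Gamma$.
\end{proof}

\subsection{Construction}
We pass to a reduction modulo $p>n$, with its lift $(\widetilde X,\widetilde D)$ modulo $p^2$. We recall the construction of \cite[Sections 2 and 4.2]{DI}; see also \cite[Section 10]{EV} and \cite{LSZ}.

Cover $\widetilde X$ by affine open sets $\widetilde U_\alpha$ with \'etale coordinates $x_1,\dots,x_n$ such that $\widetilde D$ is defined by $x_1\cdots x_n$. Some of the $x_i$ may be units. Let $\phi_\alpha$ be the lift of $F$ to $\widetilde U_\alpha$ with $\phi_\alpha(x_i)=x_i^p$. If $x$ is the product of a unit and a monomial in the $x_i$, write $\phi_\alpha(x)=x^p(1+pu_\alpha(x))$. There are linear maps
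$$\zeta_\alpha:F^*\Omega\to\Omega\ \text{ on }U_\alpha,\qquad h_{\alpha\beta}:F^*\Omega\to\cO\ \text{ on }U_\alpha\cap U_\beta,$$
characterized by
$$\zeta_\alpha(F^*\dlog x)=\dlog x+du_\alpha(x),\qquad h_{\alpha\beta}(F^*\dlog x)=u_\alpha(x)-u_\beta(x).$$

We glue the bundles $(\cO\oplus F^*\Omega)|_{U_\alpha}$ by identifying $(f,w)$ on $U_\alpha$ with $(f+h_{\alpha\beta}(w),w)$ on $U_\beta$. This gives an extension
\begin{equation}\label{ext}
0\to\cO_X\to V\to F^*\Omega\to0.
\end{equation}
The local connections $(f,w)\mapsto(df+\zeta_\alpha(w),\nabla^{\rm can}w)$ are compatible with the gluing, so they define a connection $\nabla:V\to V\otimes\Omega$. In the frame $e_0=(1,0)$, $e_i=(0,F^*\dlog x_i)$ on $U_\alpha$, it reads
\begin{equation}\label{frame}
\nabla e_0=0,\qquad\nabla e_i=e_0\otimes\dlog x_i.
\end{equation}

Put $N=\lfloor p/(n+1)\rfloor$ and $W=V(-NL)$. By \eqref{ext}, the class $c_1(W)$ is a bounded multiple of $L$, and
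\begin{equation}\label{ch2}
\ch_2(W)\Lambda^{n-2}=-\frac{\delta_\Lambda}{2(n+1)}\,p^2+O(p).
\end{equation}

\subsection{Restriction to the curve}

\begin{proposition}\label{slope}
Both $\mu^+(W|_C)$ and $\mu^+(W^\vee|_C)$ are at most $d\sigma p/a+O(1)$.
\end{proposition}

\begin{proof}
Let $E\subset V|_C$ be a non-zero $\nabla$-stable subbundle, of rank $r$. We claim that
\begin{equation}\label{stable}
\mu(E)\leq\frac n{n+1}\,\mu^+(F^*\Omega|_C).
\end{equation}
Note that the right hand side is positive.

If $E$ contains $\cO_C$, then $E/\cO_C$ is a subsheaf of $F^*\Omega|_C$ of rank $r-1$. Since $\frac{r-1}r\leq\frac n{n+1}$, the claim follows.

Otherwise $E\cap\cO_C=0$. Let $\partial$ be a derivation of the function field of $C$. By \eqref{frame}, the $p$-curvature $\Psi=\nabla_\partial^p-\nabla_{\partial^p}$ satisfies $\Psi e_0=0$ and
$$\Psi e_i=\Big(\partial^{p-1}\Big(\frac{\partial x_i}{x_i}\Big)-\frac{\partial^px_i}{x_i}\Big)e_0=-\Big(\frac{\partial x_i}{x_i}\Big)^pe_0.$$
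The last equality expresses the fact that the Cartier operator fixes $\dlog x_i$. At the generic point, $\Psi$ preserves $E$ and takes values in $\cO_C$, so it kills $E$. Thus $E$ embeds in the Frobenius pullback of
$$\ker\big(\Omega|_C\to\Omega_C^1(\log D|_C)\big)=\cO_C(-H)^{\oplus(n-1)}.$$
Hence $\mu(E)<0$, and \eqref{stable} is proved.

Combining \eqref{stable} with Lemmas \ref{conn} and \ref{nef}, we obtain
$$\mu^+(W|_C)\leq\frac{p\,a^{n-1}}{n+1}\big(n\mu_\Lambda^+(\Omega)-L\Lambda^{n-1}\big)+O(1)=\frac{d\sigma p}{na}+O(1).$$
The bundle $W|_C$ has rank $n+1$ and bounded degree. Therefore each of its quotient bundles has slope at least $-d\sigma p/a-O(1)$. This gives the bound for $W^\vee$.
\end{proof}

\subsection{Restriction to the surface}
We use Raynaud's vanishing theorem \cite[Corollaire 2.8]{DI}: Kodaira vanishing holds on a smooth projective variety of dimension at most $p$ which lifts modulo $p^2$. It applies to our reductions of $S$ and $X$.

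\begin{proposition}\label{cutoff}
For all sufficiently large $p$, we have $H^1(S,W(m))=0$ for every integer $m$ with $am\leq-\rho p$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1.} {\em Choices in characteristic zero.}
\medskip

By Lemma \ref{nef} there are $n$ sections of $G|_S$ whose wedge product $\theta$ is non-zero. Let $\Theta$ be the divisor of $\theta$, so that $\Theta\sim(nR-1)L|_S$. These sections and their adjugate matrix give maps
\begin{equation}\label{adj}
G^\vee|_S\to\cO_S^{\oplus n}\to G^\vee|_S(\Theta)
\end{equation}
whose composition is multiplication by $\theta$.

We spread out these maps, the components $\Gamma$ of $\Theta$, and their normalizations $\widetilde\Gamma$. By Lemmas \ref{nef} and \ref{conn}(2), on the reductions we have
\begin{equation}\label{bounded}
\mu^+(F^*G^\vee|_{\widetilde\Gamma})\leq O(1).
\end{equation}
The inequalities $0\leq L\Gamma\leq\Lambda\Gamma$ are preserved by reduction. The classes $\rho\Lambda+uL$ with $-R\leq u\leq1$ form a segment with ample ends, so we may assume that they are ample on all reductions.

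\medskip
\noindent{\bf Step 2.} {\em Reduction to an injectivity statement.}
\medskip

Put $P=(N-pR)L-mH$. By \eqref{ext} there is an exact sequence
$$0\to\cO_S(-NL+mH)\to W(m)|_S\to E\to0,\qquad E=F^*G^\vee(-P)|_S.$$
Since $-am\geq\rho p$, both $NL-mH$ and $P$ are ample by Step 1. Hence
$$H^1(S,\cO(-NL+mH))=H^1(S,\cO(-P))=0.$$
It is therefore enough to prove that $H^1(S,E)=0$. The Frobenius pullback of \eqref{adj} shows that
\begin{equation}\label{mult}
\theta^p:H^1(S,E)\to H^1(S,E(p\Theta))
\end{equation}
factors through $H^1(S,\cO(-P))^{\oplus n}=0$. So we only have to show that \eqref{mult} is injective.

\medskip
\noindent{\bf Step 3.} {\em The map \eqref{mult} is injective.}
\medskip

Let $0<\Theta'\leq p\Theta$ be an integral divisor. Let $\lambda\leq p$ be the least number with $\Theta'\leq\lambda\Theta$. Some component $\Gamma$ of $\Theta'$ does not occur in the effective divisor $\lambda\Theta-\Theta'$. For this component,
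$$\Theta'\Gamma\leq\lambda\Theta\Gamma\leq p(nR-1)L\Gamma.$$
As $\rho=(n+1)R$, it follows that
$$(\Theta'-P)\Gamma\leq p(\rho-1)L\Gamma-\rho p\,\Lambda\Gamma\leq-p\,\Lambda\Gamma.$$
By \eqref{bounded}, the bundle $E(\Theta')$ has no non-zero section on $\widetilde\Gamma$, and hence none on $\Gamma$. This holds as soon as $p$ exceeds a bound which is independent of $m$ and $\Theta'$. So the map
$$H^1(S,E(\Theta'-\Gamma))\to H^1(S,E(\Theta'))$$
is injective. Starting from $\Theta'=p\Theta$ and removing one component at a time, we write \eqref{mult} as a composition of injective maps.
\end{proof}

For the remaining twists we use the Riemann--Roch theorem. Define
$$\varphi(s)=\frac{(n+1)\Lambda^n}{2}\big(s^2-(\sigma-s)_+^2\big)-\frac{\delta_\Lambda}{2(n+1)}.$$

\begin{proposition}\label{surface}
Uniformly for integers $m$ with $-\rho p\leq am\leq p$, we have
$$h^0(S,W(m))-h^1(S,W(m))\geq a^{n-2}p^2\varphi(am/p)-O(p).$$
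\end{proposition}

\begin{proof}
The left hand side equals $\chi(S,W(m))-h^2(S,W(m))$. Since $c_1(W)$ is bounded, \eqref{ch2} gives
$$\chi(S,W(m))=\frac{(n+1)d}{2}\,m^2-\frac{a^{n-2}\delta_\Lambda}{2(n+1)}\,p^2+O(p).$$
By Serre duality, Lemma \ref{upper} and Proposition \ref{slope},
$$h^2(S,W(m))=h^0\big(S,W^\vee(K_S-mH)\big)\leq\frac{(n+1)d}{2}\Big(\frac{\sigma p}a-m\Big)_+^2+O(p).$$
Subtract, and use $d=a^n\Lambda^n$.
\end{proof}

\section{The proof of the main theorem}\label{S4}

\subsection{The choice of parameters}
Since $\eta+\rho\leq(n+1)^5$, the hypothesis \eqref{small} gives
$$n(n-1)(\eta+\rho)^{n-2}\delta(X,D)\leq\frac{n(n-1)}{n+1}\,\eta^nL^n<2(n+1)\eta^nL^n.$$
So we can fix a rational number $t$ with $0<t<\eta$ and
\begin{equation}\label{t}
n(n-1)(t+\rho)^{n-2}\delta(X,D)<2(n+1)t^nL^n.
\end{equation}

Put $I=\varphi(t)$ if $n=2$, and
$$I=\int_{-\rho}^t\frac{(t-s)^{n-3}}{(n-3)!}\,\varphi(s)\,ds\qquad\text{if }n\geq3.$$
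This number depends on $\epsilon$, but not on $a$. By Lemma \ref{sigma}, as $\epsilon\to0$ the function $\varphi$ converges uniformly on $[-\rho,t]$ to
$$\frac{(n+1)L^n}{2}\,s_+^2-\frac{\delta(X,D)}{2(n+1)}.$$
Here it is essential that $\rho$ does not depend on $\epsilon$. For all $n\geq2$ we obtain
$$\lim_{\epsilon\to0}I=\frac{(n+1)t^nL^n}{n!}-\frac{(t+\rho)^{n-2}\,\delta(X,D)}{2(n+1)(n-2)!}>\frac{n\,t^nL^n}{n!},$$
where the inequality is \eqref{t}. We may therefore fix $\epsilon$ so small that
\begin{equation}\label{I}
I>\frac{n(t+\sigma)^n\Lambda^n}{n!}
\end{equation}
and that $\eta L-t\Lambda=(\eta-t)L-t\epsilon A$ is big. We then fix $a$, $H$ and the flag as in Section \ref{flag}.

\subsection{Generic generation in characteristic $p$}

\begin{proposition}\label{charp}
Let $m=\lfloor tp/a\rfloor$. For all sufficiently large $p$, the bundle $F^*\Omega\otimes\cO(-NL+mH)$ is generically generated.
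\end{proposition}

\begin{proof}
This bundle is a quotient of $W(m)$, so it suffices to treat $W(m)$. We first show that
\begin{equation}\label{many}
h^0(X,W(m))\geq I\,p^n-o(p^n).
\end{equation}
For $n=2$ this follows from Proposition \ref{surface}.

For $n\geq3$ we use Lemma \ref{lower}. By Proposition \ref{cutoff}, the terms with $a(m-j)\leq-\rho p$ are non-negative. For the other terms put $s_j=a(m-j)/p$. Then
$$\binom{j+n-3}{n-3}=\Big(\frac pa\Big)^{n-3}\Big(\frac{(t-s_j)^{n-3}}{(n-3)!}+O(p^{-1})\Big).$$
Together with Proposition \ref{surface}, this gives
$$h^0(X,W(m))\geq p^n\sum_{j\geq0,\ s_j>-\rho}\frac{(t-s_j)^{n-3}}{(n-3)!}\,\varphi(s_j)\,\frac ap-O(p^{n-1}).$$
The sum is a Riemann sum for $I$ with mesh $a/p$. This proves \eqref{many}.

Suppose now that the sections of $W(m)$ generate a subsheaf of rank at most $n$. By Lemma \ref{upper} and Proposition \ref{slope},
$$h^0(X,W(m))\leq\frac{nd}{n!}\Big(\frac{(t+\sigma)p}{a}\Big)^n+O(p^{n-1})=\frac{n(t+\sigma)^n\Lambda^n}{n!}\,p^n+O(p^{n-1}).$$
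For large $p$ this contradicts \eqref{I} and \eqref{many}. Since $W$ has rank $n+1$, the proposition follows.
\end{proof}

\subsection{Return to characteristic zero}
The following use of the trace map and regularity is familiar from \cite{Kee, Pat}.

\begin{lemma}\label{trace}
Let $E$ be a vector bundle on a reduction of $X$ modulo $p>n$. If $F^*E$ is generically generated, then so is $E(K_X+(n+1)H)$.
\end{lemma}

\begin{proof}
Put $Q=F_*\cO(K_X)\otimes\cO((n+1)H)$. For $1\leq i\leq n$, Raynaud's theorem gives
$$H^i(X,Q(-i))=H^i\big(X,\cO(K_X+p(n+1-i)H)\big)=0.$$
So $Q$ is $0$-regular, and hence globally generated.

Take a generically surjective map $\cO^{\oplus l}\to F^*E$, twist it by $K_X+p(n+1)H$, and apply $F_*$. We obtain a generically surjective map $Q^{\oplus l}\to E\otimes Q$. The trace map $F_*\cO(K_X)\to\cO(K_X)$ is surjective, so $E(K_X+(n+1)H)$ is a quotient of $E\otimes Q$.
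\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k$ be a positive integer such that $k/(n+1)$, $kt/a$ and $k\eta$ are integers. Put
$$E_k=\Sym^k\Omega\otimes\cO\Big(-\frac k{n+1}L+\frac{kt}aH+H\Big).$$
On a reduction modulo $p$, with $m=\lfloor tp/a\rfloor$, we have
$$F^*E_k=\Sym^k\big(F^*\Omega\otimes\cO(-NL+mH)\big)\otimes\cO(-iL+jH+pH)$$
for some integers $0\leq i,j\leq k$. For fixed $k$ and large $p$, the last factor is globally generated. By Proposition \ref{charp} and Lemma \ref{trace}, the bundle
$$E_k'=E_k(K_X+(n+1)H)$$
is generically generated on all reductions of large characteristic.

The bundle $E_k'$ does not depend on $p$. After shrinking $T$, the formation of its global sections commutes with base change. The evaluation map is then surjective at some point of the total space of the family, hence at its generic point. So $E_k'$ is generically generated over $\mathbb C$.

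Finally, we have
$$\Sym^k\Omega\otimes\cO(-kcL-A)=E'_k\otimes\cO\big(k(\eta L-t\Lambda)-K_X-(n+2)H-A\big).$$
Since $\eta L-t\Lambda$ is big, the line bundle on the right has a non-zero section when $k$ is large. This proves the theorem.
\end{proof}

\section{The proofs of the corollaries}\label{S5}

We use the following consequence of the lemma on the logarithmic derivative.

\begin{theorem}[{\cite[Theorem 3.1]{HVX}}]\label{HVX}
Let $A'$ be an ample divisor on $X$ and $s\in H^0(X,\Sym^k\Omega\otimes\cO(-A'))$. Let $f:\mathbb C\to X$ be holomorphic, with $f(\mathbb C)\not\subset D$ and $f^*s\neq0$ as a symmetric differential. Then, for $r$ outside a set of finite measure,
$$T_{f,A'}(r)\leq kN_f^{(1)}(r,D)+O\big(\log^+T_{f,A'}(r)+\log r\big).$$
\end{theorem}

Fix $A$ and $k$ as in Theorem \ref{main}. The divisor $A'=kcL+A$ is ample. Let $Z$ be the union of $D$ and the locus where $\Sym^k\Omega\otimes\cO(-A')$ is not generated by global sections. For every non-zero tangent vector at a point outside $Z$, some section of this bundle does not vanish on that vector.

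\begin{proof}[Proof of Corollary \ref{SMT}]
In case (1), some section pulls back to a non-zero section of
$$\cO_\Gamma\big(k(K_\Gamma+(\nu^*D)_{\rm red})-\nu^*A'\big).$$
Taking degrees and using $\deg\nu^*A>0$, we obtain the inequality.

In case (2), some section satisfies $f^*s\neq0$. Theorem \ref{HVX} gives
\begin{equation}\label{smt}
kc\,T_{f,L}(r)+T_{f,A}(r)\leq kN_f^{(1)}(r,D)+O\big(\log^+T_{f,A}(r)+\log r\big).
\end{equation}
The term $T_{f,A}(r)$ absorbs the error $O(\log^+T_{f,A}(r))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GGL}]
Take $\eta=\frac1{n+1}$, so that $c=0$. Suppose that $f:\mathbb C\to X\setminus D$ is non-constant and that $f(\mathbb C)\not\subset Z$. By \eqref{smt} we have $T_{f,A}(r)=O(\log r)$ outside a set of finite measure. So $f$ extends to a morphism $\mathbb P^1\to X$, which sends at most one point to $D$. This contradicts Corollary \ref{SMT}(1), and proves (1).

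For (2), let $(Y',D')$ be a log smooth compactification of a resolution of $Y\setminus D$, with a morphism $g:Y'\to X$. The map $g^*\Omega\to\Omega^1_{Y'}(\log D')$ is generically surjective. Hence $\Sym^k\Omega^1_{Y'}(\log D')\otimes\cO(-g^*A)$ is generically generated, and its determinant is effective. As $g^*A$ is big, so is $K_{Y'}+D'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cover}]
Take $\eta=c=\frac1{2(n+1)}$. By Kawamata--Viehweg vanishing, $h^0(X,\cO(K_X+jL))$ agrees for $j\geq1$ with a polynomial of degree $n$. So for some $1\leq j\leq n+1$ there is an effective divisor
$$E_0\s, \quad\text{}$$
which we choose in the linear system $|K_X+jL|=|(j+1)L-D|$. We enlarge $Z$ by the support of $E_0$, and put $c'=(j+1)/e\leq c$.

Let $f$ be as in the statement, and suppose that $f(\mathbb C)\not\subset Z$. The first main theorem, applied to $D$ and to $E_0$, gives
$$N^{(1)}_f(r,D)\leq\frac1e\,T_{f,D}(r)+O(1)\leq c'\,T_{f,L}(r)+O(1).$$
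The $\mathbb Q$-divisor $k(c-c')L+A$ is ample. So \eqref{smt} shows, as before, that $f$ extends to a morphism $\nu:\mathbb P^1\to X$. Then
$$\#\nu^{-1}(D)\leq1+\frac1e\deg\nu^*D\leq1+c\deg\nu^*L,$$
contrary to Corollary \ref{SMT}(1).

It follows that every non-constant entire curve in $Y$ lies in the union of $\pi^{-1}(Z)$ and the locus where $\pi$ is not quasi-finite. This is a proper closed subset of $Y$.
\end{proof}

\begin{remark}\label{example}
Let $X$ be the toroidal compactification of a non-compact ball quotient by a neat lattice. Its boundary $B$ is a disjoint union of abelian varieties with negative normal bundles, and $(K_X+B)|_B$ is trivial. For all sufficiently deep sublattices $K_X$ is ample \cite{DD}. Write $B=D+B'$, where $B'\neq0$ is a union of components. Then $L=K_X+D$ satisfies the hypotheses of Theorem \ref{main}.

We have $c_2(\Omega)=c_2(\Omega_X^1(\log B))$, so Mumford's proportionality theorem \cite{Mum} gives
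$$\delta(X,D)=n\,(-B'|_{B'})^{n-1}>0.$$
Pass to a normal sublattice of index $q$. Then $(K_X+B)^n$ is multiplied by $q$. The contribution of a cusp to $\delta$ is multiplied by $q/l^n$, where $l$ is the ramification index along that cusp. So $\delta(X,D)/L^n$ tends to zero in a tower of normal sublattices with trivial intersection. In these examples $Z$ must contain $B'$.
\end{remark}

\begin{remark}
The number $\frac1{n+1}$ in Theorem \ref{main} cannot be increased. There are compact ball quotients whose totally geodesic curves $\Gamma$ are Zariski dense. On such a curve $\Omega$ has a quotient bundle of slope $K_X\Gamma/(n+1)$.
\end{remark}

\end{document}
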